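\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\E}{\mathbf E}
\renewcommand{\P}{\mathbf P}
\newcommand{\Z}{\mathbf Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fR}{\mathfrak R}
\newcommand{\fh}{\mathfrak h}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\LR}{\mathrm{LR}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tD}{\widetilde D}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\len}{len}

\title{Liouville first-passage percolation:\\ the scaling limit at every temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

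\begin{document}
\maketitle

\begin{abstract}
Give each vertex $x$ of a box of side length $S$ in $\Z^2$ the weight $e^{\gamma Y(x)}$, where $Y$ is a discrete Gaussian free field. Ding and Dunlap showed that the resulting shortest-path metric has subsequential scaling limits when $\gamma$ is very small. We prove that for every $\gamma>0$ the metric, divided by an exact power of $S$, converges to a constant multiple of the Liouville quantum gravity metric. Up to and including the critical value of $\gamma$ the convergence is uniform, and so holds in the Gromov--Hausdorff sense. Above the critical value uniform convergence is impossible, and the convergence holds in the topology of lower semicontinuous functions.
\end{abstract}

\section{Introduction}

For $S\ge2$ let $V_S=[0,S)^2\cap\Z^2$. Let $Y_S$ be the discrete Gaussian free field (DGFF) whose covariance is the Green's function of simple random walk killed on leaving $[-S,2S)^2$. Given an inverse temperature $\gamma>0$, the \emph{Liouville first-passage percolation} (FPP) distance between distinct $x,y\in V_S$ is
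\[
\dist_S(x,y)=\min_\pi\sum_{v\in\pi}e^{\gamma Y_S(v)},
\]
the minimum being over nearest-neighbor paths from $x$ to $y$ in $V_S$. We put $\dist_S(x,x)=0$. This is the model of Ding and Dunlap \cite{DD}.

Let $\xi=\gamma\sqrt{2/\pi}$. Let $h\mapsto D_h$ be the Liouville quantum gravity (LQG) metric with parameter $\xi$, and let $Q=Q(\xi)>0$ be its scaling exponent (see Subsection~\ref{ss:lqg}). There is a critical value $\xi_{\rm c}$ such that $Q>2$, $Q=2$ or $Q<2$ according as $\xi<\xi_{\rm c}$, $\xi=\xi_{\rm c}$ or $\xi>\xi_{\rm c}$. Put $\gamma_{\rm c}=\xi_{\rm c}\sqrt{\pi/2}\approx0.52$. Define
\[
d_S(x,y)=S^{-\xi Q}\dist_S\big((S-1)x,(S-1)y\big)
\]
on $\frac1{S-1}V_S$, and extend it to $x,y\in[0,1]^2$ by multilinear interpolation. Finally, let $\mathring h$ be a zero-boundary Gaussian free field (GFF) on $\Omega=(-1,2)^2$, and let $D(x,y)$ be the infimum of the $D_{\mathring h}$-lengths of paths from $x$ to $y$ in $[0,1]^2$.

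Recall that $d_S\to d$ in the \emph{lower semicontinuous topology} if, for all $(x,y)$, we have $\liminf d_S(x_S,y_S)\ge d(x,y)$ for every sequence $(x_S,y_S)\to(x,y)$, and $d_S(x_S,y_S)\to d(x,y)$ for some such sequence. This topology is metrizable.

\begin{thm}\label{thm:main}
For every $\gamma>0$ there is a constant $c=c(\gamma)\in(0,\infty)$ such that the following holds. The fields can be coupled so that, in probability as $S\to\infty$, the field $\sqrt{\pi/2}\,Y_S((S-1)\,\cdot)$ converges to $\mathring h$ against test functions, and
\[
d_S\longrightarrow cD
\]
in the lower semicontinuous topology. Moreover:
\begin{enumerate}
\item If $\gamma\le\gamma_{\rm c}$, the convergence is uniform. In particular $(V_S,S^{-\xi Q}\dist_S)$ converges in the Gromov--Hausdorff sense to $([0,1]^2,cD)$. The identity map from this space to the Euclidean square is a homeomorphism, and it is bi-H\"older if $\gamma<\gamma_{\rm c}$.
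\item If $\gamma>\gamma_{\rm c}$, then $\max d_S\to\infty$ in probability.
\end{enumerate}
\end{thm}

\begin{rem}
For $\gamma>\gamma_{\rm c}$, no other normalization $\kappa_S$ gives uniform convergence to a metric. Along a subsequence on which $\kappa_S/S^{\xi Q}$ is bounded, the diameter diverges. Along one on which it tends to infinity, the distance between any two subsquares tends to zero.
\end{rem}

\subsection{Background and related results}

Ding and Dunlap \cite{DD} proved that for sufficiently small $\gamma$, and with an inexplicit normalization, $\dist_S$ has subsequential limits, all of them bi-H\"older equivalent to the Euclidean metric. They asked for an extension to a reasonable range of $\gamma$.

Most later progress concerns the continuum model, in which the GFF is mollified by the heat kernel. Its tightness was proved for $\xi<\xi_{\rm c}$ by Ding, Dub\'edat, Dunlap and Falconet \cite{DDDF}, and for all $\xi$ by Ding and Gwynne \cite{DGt}. The subsequential limits were axiomatized in \cite{DFGPS,Pf}. They were shown to be unique by Gwynne and Miller \cite{GM} for $\xi<\xi_{\rm c}$, and by Ding and Gwynne \cite{DGu} in general. We rely on this theory throughout. Convergence to LQG metrics has also been announced for certain random planar maps \cite{OAI}.

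For the lattice model, Ang \cite{Ang} showed that discrete and continuum distances agree up to factors $S^{o(1)}$, and predicted that the two models have the same scaling limit. As far as we know, tightness on the lattice had been proved only in the range of \cite{DD}, and convergence had not been proved for any $\gamma$.

Two parts of Theorem~\ref{thm:main} appear to have no known counterpart even for the continuum model. There the normalizing constant was determined up to polylogarithmic factors in \cite[Theorem 1.11]{DGc}, where an exact power law is conjectured. Uniform convergence at criticality is left open in \cite[Remark 1.10]{DGe}. We treat only the lattice model here.

\subsection{Proof approach and the environment along a geodesic}

We use no Russo--Seymour--Welsh argument and no induction on scales. Instead we couple the DGFF with a GFF $h$ and compare the two metrics directly. In a unit square their costs differ by a random factor with all moments finite. The difficulty is that a geodesic might spend most of its length in the rare squares where this factor is large. Theorem~\ref{thm:env} rules this out: the average of a local observable along a geodesic is bounded by its $L^{16}$ norm, uniformly in the size of the system.

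In Section~\ref{s:cross} we deduce that crossing distances are of order exactly $S^{\xi Q}$. In Section~\ref{s:var} we show that their subsequential limits are functions of $h$. In Section~\ref{s:lim} we identify these limits using the uniqueness theorem of \cite{DGu}, and we apply Theorem~\ref{thm:env} again to show that the multiplicative constant does not depend on the subsequence. Section~\ref{s:box} treats the boundary of the box and uniform convergence.

Several of our tools come from earlier work. Attracting a geodesic by subtracting a bump function is central to \cite{GM,DGu}. Comparing two metrics through good annuli is the method of \cite{GMl,DGc}. Those papers find a good annulus around every point by a union bound, which requires a number of scales growing with the system. We use the \emph{first} good annulus around each point, and charge its cost to the length of the geodesic. The environment seen from LQG geodesics was studied from a different angle in \cite{BBG}. Lemma~\ref{lem:frost} adapts an argument from the regularity theory of supercritical geodesics \cite{Pf,DGr}, and the chaining in Section~\ref{s:box} follows \cite{DD}.

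\section{Preliminaries}

\subsection{Notational conventions}

Constants $C$ may depend on $\xi$ and change from line to line, but they never depend on the scale. We write $\|\cdot\|_p$ for the $L^p(\P)$ norm.

\paragraph{Boxes.} Rectangles are closed and axis-parallel, and diameters are taken in the max norm. Let $B_r(z)$ be the open disc of radius $r$ about $z$, and let $\fB_r(z)=z+[-r,r]^2$. Let $\fA_r(z)$ be the closure of $\fB_{2r}(z)\setminus\fB_r(z)$. It is the union of four rectangles with sides $4r$ and $r$. A rectangle is \emph{$\Lambda$-comparable to $(z,r)$} if it lies in $\fB_{\Lambda r}(z)$ and its sides have length at least $r/\Lambda$.

\paragraph{Paths.} We use two models side by side. In the \emph{continuum model} the cost of a continuous path $P$ is its $D_h$-length $\len(P)$. In a \emph{lattice model} the cost of a nearest-neighbor path is the sum of its vertex weights. Lattice paths are drawn in the plane together with their edges.

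In either model, $\mu_P(W)$ is the cost of the part of $P$ in the set $W$. We let $\Psi(A,A';\fR)$ be the least cost of a path from $A$ to $A'$ in $\fR$, and $\Psi_\LR(\fR)$ the least cost of a left--right crossing of $\fR$. Everything said about left--right crossings applies equally to bottom--top crossings. A crossing is \emph{easy} if it joins the longer sides and \emph{hard} if it joins the shorter sides.

For the four rectangles forming $\fA_r(z)$, let $\alpha_r(z)$ be the minimum of the easy crossing distances and $\beta_r(z)$ the sum of the hard crossing distances. Every path $P$ from $\fB_r(z)$ to $\partial\fB_{2r}(z)$ satisfies $\mu_P(\fA_r(z))\ge\alpha_r(z)$. A union of four hard crossings is called a \emph{ring}. It is connected and meets every such $P$. Unless we say otherwise, we use the ring of least cost $\beta_r(z)$. A superscript, as in $\Psi^h$ or $\Psi^\eta$, indicates the model when necessary.

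\subsection{Properties of the LQG metric}\label{ss:lqg}

Let $h$ be a whole-plane GFF, associated with the inner product $(f,g)_\nabla=\frac1{2\pi}\int\nabla f\cdot\nabla g$. Write $h_r(z)$ for its circle averages, normalize it by $h_1(0)=0$, and put
\[
w_r(z)=r^{\xi Q}e^{\xi h_r(z)}.
\]
Metrics may take the value $\infty$. For a metric $d$, we write $d(\cdot,\cdot;U)$ for the infimum of the $d$-lengths of paths in $U$. We write $e^{\xi f}\cdot d$ for the metric obtained by minimizing over paths the integral of $e^{\xi f}$ against $d$-length.

A \emph{weak LQG metric} is a measurable map $g\mapsto\tD_g$ from distributions to lower semicontinuous metrics on the plane with the following properties. In I--IV, $g$ is $h$ plus a possibly random continuous function, and the statements hold almost surely.
\begin{enumerate}
\item[I.] $\tD_g$ is a length metric.
\item[II.] For each deterministic open $U$, $\tD_g(\cdot,\cdot;U)$ is a function of $g|_U$.
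\item[III.] $\tD_{g+f}=e^{\xi f}\cdot\tD_g$ for all continuous $f$.
\item[IV.] For each deterministic $z$, $\tD_{g(\cdot+z)}=\tD_g(\cdot+z,\cdot+z)$.
\item[V.] For each Euclidean annulus $A$, the $\tD_h$-distances across and around $rA$, divided by $w_r(0)$, are tight in $(0,\infty)$ as $r>0$ varies.
\end{enumerate}
We use the following published results.
\begin{enumerate}
\item[(F1)] The LQG metric $g\mapsto D_g$ is a weak LQG metric, and $D_h(r\cdot,r\cdot)=r^{\xi Q}D_{h(r\cdot)}$ a.s.\ for each $r>0$. Every weak LQG metric is a deterministic positive multiple of it \cite[Theorems 1.8 and 1.13, Lemma 1.15]{DGu}.
\item[(F2)] If $\fR$ is $\Lambda$-comparable to $(z,r)$, then $\E(\Psi^h_\LR(\fR)/w_r(z))^p\le C_{p,\Lambda}$ for every real $p$. This follows from \cite[Proposition 1.8]{Pf}, since by monotonicity finitely many shapes suffice.
\item[(F3)] The Euclidean metric is locally H\"older continuous with respect to $D_h$. If $Q<2$, there is a dense set of points at infinite $D_h$-distance from all other points \cite[Propositions 1.10 and 1.11]{Pf}.
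\item[(F4)] If $Q\ge2$, there is a $\vartheta>0$ such that a.s.\ $D_h(x,y)\,(\log\frac1{|x-y|})^{\vartheta}$ is bounded over $x,y$ in any bounded set with $0<|x-y|\le\frac12$. See \cite[Theorem 1.7]{DFGPS} for $Q>2$ and \cite[Theorem 1.7]{DGe} for $Q=2$.
\end{enumerate}
By (F3) and the Arzel\`a--Ascoli theorem, paths of bounded length in a compact set have subsequential uniform limits after reparametrization. Length is lower semicontinuous under such limits. In particular optimal crossings exist, and we always choose them measurably. For a field that differs from $h$ locally by a continuous function, such as $\mathring h$, lengths are defined through III.

\subsection{Properties of the field}

\subsubsection{Coupling of the discrete and continuum fields}

Let $K_0$ be the indicator of $\fB_{1/2}(0)$, and let $K$ be its convolution with a smooth radial probability density supported in $B_{1/4}(0)$. A \emph{noise} is a centered stationary Gaussian field $\zeta$ on $\Z^2$, independent of $h$, whose spectral density lies between two positive constants. It defines a lattice model with weights $e^{\xi\eta(v)}$, where
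\begin{equation}\label{eq:eta}
\eta(v)=(h,K(\cdot-v))+\zeta(v),\qquad v\in\Z^2.
\end{equation}

\begin{lem}\label{lem:couple}
There is a noise for which $\sqrt{2/\pi}\,\eta$ is a whole-plane DGFF modulo an additive constant.
\end{lem}

\begin{proof}
Let $\omega(u)=4-2\cos u_1-2\cos u_2$. With respect to $du/(2\pi)^2$ on $[-\pi,\pi]^2$, the DGFF multiplied by $\sqrt{\pi/2}$ has spectral density $2\pi/\omega$. The field $h$ has spectral density $2\pi/|u|^2$ on $\mathbf R^2$. So we must give $\zeta$ the density $2\pi\mathsf g$, where
\[
\mathsf g(u)=\frac1{\omega(u)}-\sum_{m\in\Z^2}\frac{|\widehat K(u+2\pi m)|^2}{|u+2\pi m|^2}.
\]
We have $|\widehat K|\le|\widehat K_0|$ and $\omega(u)\le|u+2\pi m|^2$. Also $\sum_m|\widehat K_0(u+2\pi m)|^2=1$, because the integer translates of $K_0$ are orthonormal. Hence
\[
|\widehat K_0(u)|^2\Big(\frac1{\omega(u)}-\frac1{|u|^2}\Big)\le\mathsf g(u)\le\Big(\frac1{\omega(u)}-\frac1{|u|^2}\Big)+\frac{1-|\widehat K(u)|^2}{|u|^2}.
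\]
On $[-\pi,\pi]^2$ we have $\omega(u)\asymp|u|^2$, $|u|^2-\omega(u)\asymp|u|^4$, $|\widehat K_0|\ge4/\pi^2$ and $1-|\widehat K(u)|^2\le C|u|^2$. Thus $\mathsf g\asymp1$.
\end{proof}

\subsubsection{Decoupling}

A random variable is \emph{local in} an open set $U$ if it is a function of $\zeta|_U$ and of the variables $(h,\phi)$ with $\phi\in C_c^\infty(U)$ and $\int\phi=0$. A ratio of two costs is unchanged when a constant is added to $h$, so it is local in any open set containing the region on which the costs depend.

\begin{lem}\label{lem:dec}
Let $U'$ be a bounded connected Lipschitz domain, and let $U$ be open with $\overline U\subset U'$. Suppose that no point lies in more than $m$ of the finitely many sets $z_j+r_jU'$. If each event $E_j$ is local in $z_j+r_jU$, then
\[
\P\Big[\bigcap_jE_j\Big]\le\prod_j\P[E_j]^{1/p_0},
\]
where $p_0$ depends only on $U$, $U'$, $m$ and the law of the noise.
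\end{lem}

\begin{proof}
Chen, Dafnis and Paouris \cite[Theorem 1]{CDP} proved the following. If the covariance matrix of jointly Gaussian centered vectors $X_j$ is at most $p_0$ times its block diagonal part, then $\E\prod f_j(X_j)\le\prod\|f_j(X_j)\|_{p_0}$ for all measurable $f_j\ge0$. This extends to countable Gaussian families by martingale convergence. So it suffices to show that $\Var\sum X_j\le p_0\sum\Var X_j$ when $X_j$ is a linear functional local in $z_j+r_jU$. We may treat $\zeta$ and $h$ separately.

For $\zeta$ the bound holds because variances are comparable to squared $\ell^2$ norms of the coefficients. For $h$, let $X_j=(h,\phi_j)$, and recall that $\|(h,\phi)\|_2=\sup\{(f,\phi):\|f\|_\nabla\le1\}$. Fix a cutoff $\chi\in C_c^\infty(U')$ equal to $1$ on $U$, and let $\chi_j$ be its rescaled copies. Let $\bar f_j$ be the mean of $f$ on $z_j+r_jU'$. The Poincar\'e inequality gives $\sum_j\|\chi_j(f-\bar f_j)\|_\nabla^2\le Cm\|f\|_\nabla^2$. Therefore
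\[
\Big(f,\sum_j\phi_j\Big)=\sum_j\big(\chi_j(f-\bar f_j),\phi_j\big)\le\sqrt{Cm}\,\|f\|_\nabla\Big(\sum_j\Var X_j\Big)^{1/2}.\qedhere
\]
\end{proof}

Next fix a disc $B=B_r(z)$, and suppose for the moment that $h$ is normalized on a circle disjoint from $B$. On $B$ write $h=h^0+\fh$, where $\fh$ is harmonic and $h^0$ is a zero-boundary GFF independent of the field outside $B$. Let $\chi\in C^\infty_c(B)$ be the rescaled copy of a fixed cutoff, equal to $1$ on $B_{r/2}(z)$. Put
\[
\cN_r(z)=\|\chi\,(\fh-\fh(z))\|_\nabla.
\]
This variable is local in any annulus containing $\partial B$, and its law does not depend on $r$ or $z$. It has a Gaussian tail by Fernique's theorem.

\begin{lem}\label{lem:cond}
Suppose that the noise is i.i.d., and let $\cF$ be generated by $h$ and $\zeta$ outside $B$. If $X\ge0$ is local in $B_{r/2}(z)$, then $\E[X\mid\cF]\le Ce^{\cN_r(z)^2/2}\|X\|_4$.
\end{lem}

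\begin{proof}
After integrating out the noise in $B$, we may assume that $X=X(h)$. Let $f=\chi(\fh-\fh(z))$ and $\cN=\|f\|_\nabla$, so that $X(h)=X(h^0+f)$. The Cameron--Martin theorem and the Cauchy--Schwarz inequality give
\[
\E[X\mid\cF]\le e^{\cN^2/2}\|X(h^0)\|_2
\quad\text{and}\quad
e^{-\cN^2}\|X(h^0)\|_2^4\le\E[X^4\mid\cF].
\]
Take expectations in the second inequality and substitute into the first.
\end{proof}

\subsection{Gluing}

The next lemma lets us reroute a path without leaving a given rectangle.

\begin{lem}\label{lem:barrier}
Let $\fR$ be a rectangle that meets $\fB_{s/2}(z)$ and has both sides longer than $4s$. The ring in $\fA_s(z)$ contains a connected union of subpaths $J\subset\fR$ with the following property. Every connected subset of $\fR$ that meets $\fB_{s/2}(z)$ and has diameter greater than $4s$ also meets $J$.
\end{lem}

\begin{proof}
Take $z=0$. After reflections, $\fR\cap\fB_{2s}(0)=[x,2s]\times[y,2s]$ with $x,y\in[-2s,s/2]$. Discard the left crossing if $x>-2s$, and the bottom crossing if $y>-2s$. Run each remaining horizontal crossing from its right end until it reaches abscissa $x$. Run each remaining vertical crossing from its top end until it reaches ordinate $y$. Consecutive pieces meet in the corner squares of the annulus. Their union has the shape of an O, a U or an L, with any free ends on $\partial\fR$. It therefore separates $\fB_{s/2}(0)\cap\fR$ from $\fR\setminus\fB_{2s}(0)$ within $\fR$.
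\end{proof}

We also need to convert paths from one model to the other. For a path $P$, the set
\[
V(P)=\{v\in\Z^2:P\cap\fB_1(v)\ne\emptyset\}
\]
is connected in $\Z^2$. Also, the rings in $\fA_r(z)$ and $\fA_r(z')$ intersect whenever $z$ and $z'$ are neighbors in $r\Z^2$. Now let $\fR$ have integer corners and sides longer than $4$. Obtain $\fR^+$ and $\fR^-$ by moving its top and bottom sides outward and inward, respectively, by $2$. If $P$ is a continuous left--right crossing of $\fR^-$ and $\pi$ is a lattice left--right crossing of $\fR$, then
\begin{equation}\label{eq:convert}
\Psi^\eta_\LR(\fR)\le\sum_{v\in V(P)}e^{\xi\eta(v)},\qquad
\Psi^h_\LR(\fR^+)\le\sum_{v\in\pi}\beta^h_1(v),\qquad
\sum_{v\in V(P)}\alpha_1^h(v)\le25\len(P).
\end{equation}
The last inequality holds because no point lies in more than $25$ of the squares $\fB_2(v)$.

\section{The environment along a geodesic}

The following estimate is the main ingredient of the paper.

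\begin{thm}\label{thm:env}
Consider either the continuum model, or the lattice model \eqref{eq:eta} with i.i.d.\ noise. Let $N\ge1$, and let $\fR$ be a rectangle with side lengths in $[N,\Lambda N]$, with integer corners in the lattice case. Let $\Gamma$ be an optimal left--right crossing of $\fR$, of cost $T$. For $z\in\Z^2$ let $F_z\ge0$ be local in $B_{50}(z)$. Then
\begin{equation}\label{eq:env}
\E\bigg[\frac1T\sum_{z\in V(\Gamma)}w_1(z)F_z\bigg]\le C\sup_z\|F_z\|_{16},
\end{equation}
where $C$ depends only on $\xi$, $\Lambda$ and, in the lattice case, the variance of the noise.
\end{thm}

\begin{rem}\label{rem:scale}
In the continuum model $F_z$ may depend on an arbitrary noise, since the noise can be integrated out first. By scaling, for any $r\le N$ we may then replace the sum in \eqref{eq:env} by the sum of $w_r(z)F_z$ over those $z\in r\Z^2$ for which $\Gamma$ meets $\fB_r(z)$. Here $F_z$ must be local in $B_{50r}(z)$, and the constant is unchanged.
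\end{rem}

\begin{proof}
Adding a constant to $h$ changes neither side of \eqref{eq:env}, so we normalize $h$ on a circle far from $\fR$. Fix $z\in\Z^2$ such that $\fB_1(z)$ meets $\fR$.

\emph{Step 1: good scales.} For $k\ge1$ let $s=s_k=400^k$ and $\widehat w=w_{s/4}(z)$. Let $\varphi$ be the rescaled copy of a fixed smooth function with values in $[0,1]$, such that $\varphi=1$ on $\fB_{5s/2}(z)$ and $\varphi=0$ outside $\fB_{3s}(z)$. The norm $\|\varphi\|_\nabla$ does not depend on $s$. Let $E_k$ be the event that
\[
\beta_s(z)\le e^k\widehat w,\qquad
\alpha_s(z)\wedge\alpha_{4s}(z)\ge e^{-k}\widehat w,\qquad
|(h,\varphi)_\nabla|\le k,\qquad
\cN_{s/4}(z)\le k.
\]
It is local in $\{x:s/8<|x-z|<12s\}$. It also belongs to the $\sigma$-field $\cF_k$ generated by the fields outside $B_{s/4}(z)$.

We claim that $\P[E_k^c]\le C_ae^{-ak}$ for every $a$. The last two conditions concern variables with Gaussian tails. In the continuum model, the first two are handled by (F2) and Markov's inequality. In the lattice model put
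\[
X=\max_{v\in\Z^2\cap\fB_{9s}(z)}\Big(\frac{e^{\xi\eta(v)}}{\alpha_1^h(v)}\vee\frac{\beta_1^h(v)}{e^{\xi\eta(v)}}\Big).
\]
By \eqref{eq:convert}, each rectangle $\fR'$ in the definition of $E_k$ satisfies
\[
X^{-1}\Psi^h_\LR(\fR'^+)\le\Psi^\eta_\LR(\fR')\le25X\,\Psi^h_\LR(\fR'^-).
\]
Each term in the maximum has all moments bounded, so $\P[X>e^{k/2}]\le C_ps^2e^{-pk/2}$ for every $p$. The claim follows from this and (F2).

Let $O_k=\bigcap_{j<k}E_j^c$. This event is local in $B_{s_k/8}(z)$. Lemma~\ref{lem:dec} lets us multiply the bounds over $j<k$, and we obtain
\begin{equation}\label{eq:Ok}
\P[O_k]\le C_ae^{-ak^2}\qquad\text{for every }a.
\end{equation}

\emph{Step 2: attracting the geodesic.} Suppose that $s=s_k\le N/20$, and put $I=\fB_{s/2}(z)$. Let $T^\circ$ be the infimum of the costs of left--right crossings of $\fR$ that avoid $I$. Let $T^\dagger$ be the infimum of $\mu_{P_1}(I^c)+\mu_{P_2}(I^c)$ over paths $P_1,P_2\subset\fR$ that start on the left and right sides, respectively, and end on first hitting $I$. Both $T^\circ$ and $T^\dagger$ are $\cF_k$-measurable, and hence so is the event $H=\{T^\dagger\le T^\circ\}$. If $z\in V(\Gamma)$, then $T^\dagger\le T\le T^\circ$. Thus
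\begin{equation}\label{eq:hit}
\one\{z\in V(\Gamma)\}/T\le\one_H/T^\dagger.
\end{equation}
We will show that
\begin{equation}\label{eq:attract}
\E\big[\one_{E_k\cap H}\,\widehat w/T^\dagger\big]\le e^{Ck^2}\,\E\,\Theta(h),
\qquad\text{where }\Theta(h)=\mu_\Gamma(\fB_{8s}(z))/T.
\end{equation}

Let $\lambda=e^{-2k}/4$, define $M$ by $e^{-\xi M}=\lambda$, and put $h'=h-M\varphi$. Replacing $h$ by $h'$ multiplies costs in $\fB_{2s}(z)$ by $\lambda$. It does not change costs outside $\fB_{3s+1}(z)$, and it increases no cost.

Work on $E_k\cap H$, and take nearly optimal $P_1,P_2$. At least one of them crosses $\fA_s(z)$, so their total cost outside $I$ drops by at least $(1-\lambda)\alpha_s(z)$. The set $J$ of Lemma~\ref{lem:barrier} meets the union of $P_1$ with the left side of $\fR$, and also the union of $P_2$ with the right side. Joining these through $J$ gives
\[
T(h')\le T^\dagger-(1-\lambda)\alpha_s(z)+\lambda\beta_s(z)<T^\dagger\le T^\circ.
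\]
A crossing that avoids $\fB_{4s}(z)$ has $h'$-cost at least $T^\circ$. Therefore every optimal crossing for $h'$ enters $\fB_{4s}(z)$. Since $N\ge20s$, it also crosses $\fA_{4s}(z)$, where costs are unchanged. It follows that
\[
\Theta(h')\ge\alpha_{4s}(z)/T^\dagger\ge e^{-k}\widehat w/T^\dagger\qquad\text{on }E_k\cap H.
\]
On the other hand $M\le Ck$, so the Cameron--Martin theorem gives
\[
\E\,\Theta(h)=\E\big[\Theta(h')\,e^{M(h,\varphi)_\nabla-M^2\|\varphi\|_\nabla^2/2}\big]\ge e^{-Ck^2}\,\E[\Theta(h')\one_{E_k}].
\]
The last two displays prove \eqref{eq:attract}.

\emph{Step 3: summing over the first good scale.} The increment $h_1(z)-h_{s/4}(z)$ is independent of $\cF_k$ and has variance $\log(s/4)$. The variable $F_z\one_{O_k}$ is local in $B_{s/8}(z)$. By the Cauchy--Schwarz inequality and Lemma~\ref{lem:cond}, on $E_k$ we have
\[
\E[w_1(z)F_z\one_{O_k}\mid\cF_k]\le e^{Ck}\,\widehat w\,\E[F_z^2\one_{O_k}\mid\cF_k]^{1/2}
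\le e^{Ck^2}\,\widehat w\,\|F_z\|_{16}\,\P[O_k]^{1/16}.
\]
Combining this with \eqref{eq:hit} and \eqref{eq:attract} yields
\[
\E\Big[\frac{\one\{z\in V(\Gamma)\}}T\,w_1(z)F_z\one_{O_k\cap E_k}\Big]
\le e^{Ck^2}\P[O_k]^{1/16}\|F_z\|_{16}\,\E\frac{\mu_\Gamma(\fB_{8s}(z))}T.
\]
Now $\sum_z\mu_\Gamma(\fB_{8s}(z))\le Cs^2T$. So by \eqref{eq:Ok} with $a$ large, the sum of these terms over all $z$ and all $k$ with $s_k\le N/20$ is at most $C\sup_z\|F_z\|_{16}$.

It remains to consider the event $O_{k_*}$, where $k_*$ is the least $k\ge1$ with $s_k>N/20$. We have $\|w_1(z)/T\|_2\le CN^C$. This follows from (F2) in the continuum model, and from $T\ge\min_{v\in\fR}e^{\xi\eta(v)}$ on the lattice. There are at most $CN^2$ relevant points $z$, so by H\"older's inequality the remaining contribution is at most
\[
CN^C\,\P[O_{k_*}]^{1/4}\sup_z\|F_z\|_4.
\]
Since $N\le20\cdot400^{k_*}$, another application of \eqref{eq:Ok} completes the proof.
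\end{proof}

\section{Crossing distance bounds}\label{s:cross}

From now on $\zeta$ is the noise of Lemma~\ref{lem:couple}.

\begin{prop}\label{prop:cross}
Fix $\Lambda$. Let $\fR$ range over the rectangles with integer corners that are $\Lambda$-comparable to $(z,r)$, for all $z$ and all $r\ge1$. Then the variables $\Psi^\eta_\LR(\fR)/w_r(z)$ are tight in $(0,\infty)$, and bounded in $L^p$ for every $p<\infty$.
\end{prop}

\begin{proof}
We may assume that $r>10\Lambda$, since otherwise only boundedly many lognormal weights are involved.

\emph{Upper bound.} Apply Theorem~\ref{thm:env} to the continuum model in $\fR^-$, with $F_v=e^{\xi\eta(v)}/w_1(v)$. Together with \eqref{eq:convert}, it gives $\E[\Psi^\eta_\LR(\fR)/\Psi^h_\LR(\fR^-)]\le C$.

\emph{Lower bound.} Let $\sigma^2$ be an upper bound for the spectral density of $\zeta$. Choose an independent stationary Gaussian field $\zeta'$ so that the two densities add up to $\sigma^2$. Then $\eta'=\eta+\zeta'$ is of the form \eqref{eq:eta} with i.i.d.\ noise. Evaluating the $\eta'$-cost of the optimal crossing for $\eta$ shows that
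\[
\E[\Psi^{\eta'}_\LR(\fR)/\Psi^\eta_\LR(\fR)]\le e^{\xi^2\sigma^2/2}.
\]
Now apply Theorem~\ref{thm:env} to $\eta'$, with $F_v=\beta_1^h(v)/w_1(v)$. Together with \eqref{eq:convert}, it gives $\E[\Psi^h_\LR(\fR^+)/\Psi^{\eta'}_\LR(\fR)]\le C$. These three bounds and (F2) imply tightness in $(0,\infty)$.

\emph{Moments.} Let $t$ be large and $m=\lceil(\log t)^2\rceil$. We claim that for every $p$,
\begin{equation}\label{eq:tail}
\P[\Psi^\eta_\LR(\fR)>t\,w_r(z)]\le Ce^{-m/C}+C_pm^{C_p}t^{-p}.
\end{equation}
This suffices. If $r\le m$, then \eqref{eq:tail} follows by considering a straight crossing.

Otherwise let $u=\lfloor r/m\rfloor$. Consider the sites $x\in u\Z^2\cap\fR$ at distance at least $2u$ from the top and bottom of $\fR$. Call $x$ \emph{closed} if $\beta^\eta_u(x)>Lw_u(x)$, and \emph{open} otherwise. By tightness and Lemma~\ref{lem:dec}, we can choose the constant $L$ so that any $j$ given sites are all closed with probability at most $100^{-j}$.

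If there is no left--right path of open sites, then there is a bottom--top path of closed sites, with diagonal steps allowed. Counting such paths shows that this has probability at most $Ce^{-m/C}$. If there is an open path, its rings contain a crossing of $\fR$, so $\Psi^\eta_\LR(\fR)\le L\sum_xw_u(x)$. The sum has at most $Cm^2$ terms, and $\Var(h_u(x)-h_r(z))\le C\log m$. Markov's inequality now gives \eqref{eq:tail}.
\end{proof}

\section{Variation upper bounds}\label{s:var}

We now rescale. The \emph{$n$th model} lives on $\frac1n\Z^2$ and has weights $n^{-\xi Q}e^{\xi\eta_n(v)}$, where
\begin{equation}\label{eq:etan}
\eta_n(v)=(h,K_n(\cdot-v))+\zeta(nv),\qquad K_n=n^2K(n\,\cdot).
\end{equation}
We mark its distances with a superscript $n$, and round the corners of rectangles down to the lattice. By (F1), the pair consisting of the $n$th model and $D_h$ has the law of the pair studied so far, shrunk by a factor $n$, up to a common factor in all costs. In particular Proposition~\ref{prop:cross} applies to $\Psi^n_\LR(\fR)/w_r(z)$ for $r\ge1/n$.

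A triple $(A,A',\fR)$ is \emph{admissible} if $\fR$ is a rectangle, $A,A'\subset\fR$ are disjoint rectangles or nondegenerate axis-parallel segments, and all corners are rational. For such a triple, $\Psi^n(A,A';\fR)$ is bounded above by a finite sum, and below by a finite minimum, of crossing distances. It is therefore tight in $(0,\infty)$. The goal of this section is to show that it is asymptotically determined by $h$.

\subsection{The cost of a geodesic in a small box}

\begin{lem}\label{lem:scales}
There is a constant $L$ such that the following holds for every bounded set $W$ and all $m,n$ with $16^{m+1}\le n$. With probability at least $1-C_W4^{-6m}$, every $z\in4^{-2m-1}\Z^2\cap W$ satisfies $\beta^n_s(z)\le L\alpha^n_s(z)$ for at least half of the scales $s=4^{-j}$, $m<j\le2m$.
\end{lem}

\begin{proof}
Given $\eps>0$, Proposition~\ref{prop:cross} provides an $L$ for which each inequality fails with probability at most $\eps$. By Lemma~\ref{lem:dec}, a given $z$ then fails with probability at most $2^m\eps^{m/(2p_0)}$. This is at most $4^{-10m}$ if $\eps$ is small. Now take a union bound over $z$.
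\end{proof}

Fix an admissible triple. Let $\Gamma$ be the geodesic for $\Psi^n(A,A';\fR)$, and let $\nu_n$ be $\mu_\Gamma$ normalized to be a probability measure.

\begin{lem}\label{lem:frost}
There is a $\theta\in(0,1)$ such that the variables
\[
t_n=1\vee\sup_{x,\ \delta\ge1/n}\delta^{-\theta}\nu_n(\fB_\delta(x))
\]
have bounded expectations.
\end{lem}

\begin{proof}
Let $s$ be small compared with the dimensions of the triple, and suppose that $\Gamma$ meets $\fB_{s/2}(z)$. By Lemma~\ref{lem:barrier}, we can bypass everything between the first and last visits of $\Gamma$ to this square, at cost at most $\beta^n_s(z)$. Since $\Gamma$ is optimal, $\mu_\Gamma(\fB_{s/2}(z))\le\beta^n_s(z)$. We also have $\mu_\Gamma(\fA_s(z))\ge\alpha^n_s(z)$. So if $\beta^n_s(z)\le L\alpha^n_s(z)$, then
\[
\nu_n(\fB_{2s}(z))\ge(1+1/L)\,\nu_n(\fB_{s/2}(z)).
\]
This inequality is trivial if $\Gamma$ misses $\fB_{s/2}(z)$.

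Let $m$ be large and let $W$ be a neighborhood of $\fR$. On the event of Lemma~\ref{lem:scales}, iterating the inequality gives $\nu_n(\fB_{4^{-2m-2}}(x))\le(1+1/L)^{-m/2}$ for all $x$. Choose $\theta$ so that the right side is at most $4^{-2m\theta}$. Then $\E t_n\le C+C\sum_m4^{2m}4^{-6m}<\infty$.
\end{proof}

\subsection{Variance of the crossing distance}

\begin{prop}\label{prop:compact}
For each admissible triple, the sequence $\Phi_n=\log\Psi^n(A,A';\fR)$ is relatively compact in $L^2(\P)$, and its limit points are functions of $h$.
\end{prop}

\begin{proof}
Let $X_1,X_2,\dots$ be an orthonormal basis of the Gaussian Hilbert space $\mathcal H$ of $h$. Let $\cG_m=\sigma(X_1,\dots,X_m)$, and let $\Pi_m$ be the projection onto the span of $X_1,\dots,X_m$. For a deterministic measure $\nu$, write $\iota(\nu)$ for $(h,\nu)$ regarded as an element of $\mathcal H$.

Let $\mathcal M_t$ be the set of probability measures on a fixed compact neighborhood of $\fR$ that satisfy $\nu(\fB_\delta(x))\le t\delta^\theta$ for all $x$ and $\delta$. This set is weakly compact. The covariance kernel of $h$ is $-\log|x-y|$ plus a continuous function, and its singularity is uniformly integrable over pairs of measures in $\mathcal M_t$. Hence $\iota(\mathcal M_t)$ is compact in $\mathcal H$, and $\|\iota(\nu)\|^2_{\mathcal H}\le C(1+\log t)$ on $\mathcal M_t$ for $t\ge1$.

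The measure $\bar\nu_n=\nu_n*K_n$ belongs to $\mathcal M_{Ct_n}$. Since $\Pi_m$ converges to the identity uniformly on compact sets, Lemma~\ref{lem:frost} implies that
\begin{equation}\label{eq:energy}
\sup_n\E\|\iota(\bar\nu_n)\|^2_{\mathcal H}<\infty,\qquad
\lim_{m\to\infty}\sup_n\E\|(1-\Pi_m)\iota(\bar\nu_n)\|^2_{\mathcal H}=0.
\end{equation}

Now $\Phi_n$ is a Lipschitz function of the Gaussian vector $(\eta_n(v))_{v\in\fR}$, with gradient $(\xi\nu_n(v))_v$ almost everywhere. The Gaussian Poincar\'e inequality, applied conditionally on $\cG_m$, gives
\begin{equation}\label{eq:poincare}
\E\Var(\Phi_n\mid\cG_m)\le\xi^2\,\E\|(1-\Pi_m)\iota(\bar\nu_n)\|^2_{\mathcal H}+C\,\E\sum_v\nu_n(v)^2.
\end{equation}
The last term comes from $\zeta$, whose spectral density is bounded. It is at most $Cn^{-\theta}\E t_n$. Thus $\limsup_n\|\Phi_n-\E[\Phi_n\mid\cG_m]\|_2\to0$ as $m\to\infty$.

The case $m=0$ of \eqref{eq:poincare}, together with tightness, shows that $\Phi_n$ is bounded in $L^2$. By the first part of \eqref{eq:energy}, for fixed $m$ the functions $\E[\Phi_n\mid\cG_m]$ are then bounded in the Gaussian Sobolev space $W^{1,2}(\mathbf R^m)$. This space embeds compactly in $L^2$, as one sees from the Hermite expansion. Both assertions follow.
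\end{proof}

\section{Limits of FPP metrics}\label{s:lim}

\subsection{Subsequential convergence}

Let $d$ be a metric on the plane, and let $\ell_f(P)$ be the integral of $e^{\xi f}$ along $P$ against $d$-length. Let $\psi_n(\pi;f_n)$ be the cost of $\pi$ in the $n$th model after the weights are multiplied by $e^{\xi f_n}$. We say that the models \emph{converge pathwise} to $d$ along a sequence of integers $n$ if the following hold whenever $f$ is continuous and $f_n\to f$ locally uniformly.
\begin{enumerate}
\item[(P1)] Let $\pi_n$ be lattice paths of bounded cost in a bounded set, given for infinitely many $n$. After reparametrization, a subsequence converges uniformly to a path $P$ with $\ell_f(P)\le\liminf\psi_n(\pi_n;f_n)$.
\item[(P2)] Let $P$ be a nonconstant path of finite $d$-length, and let $\eps>0$. For all large $n$ there is a lattice path $\pi_n$ in the $\eps$-neighborhood of $P$, with endpoints within $\eps$ of those of $P$, such that $\psi_n(\pi_n;f_n)\le\ell_f(P)+\eps$.
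\item[(P3)] Let $x$ be at finite $d$-distance from some other point, and let $\eps>0$. There are $z$ and $s<\eps$ such that $x\in\fB_{s/2}(z)$ and $\limsup_n\beta^n_s(z)<\eps$.
\end{enumerate}

\begin{prop}\label{prop:sub}
Every sequence $n\to\infty$ has a subsequence along which the models a.s.\ converge pathwise to $cD_h$, for some deterministic $c\in(0,\infty)$.
\end{prop}

\begin{proof}
By Proposition~\ref{prop:compact}, we may pass to a subsequence along which
\[
\Psi^n(A,A';\fR)\to\tau_h(A,A';\fR)\in(0,\infty)\qquad\text{a.s.}
\]
for all admissible triples, where $\tau_h$ is a function of $h$. In particular $\alpha^n_s(z)$ and $\beta^n_s(z)$ have limits in $(0,\infty)$ for rational $s$ and $z$.

For any distribution $g$, define $\Psi^{n,g}$ by putting $g$ in place of $h$ in \eqref{eq:etan}. Set $\tD_g(x,x)=0$, and for $x\ne y$ set
\begin{equation}\label{eq:tD}
\tD_g(x,y)=\sup_{\delta>0}\ \inf_{\fR}\ \liminf_n\Psi^{n,g}(\fB_\delta(x),\fB_\delta(y);\fR).
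\end{equation}
This function is lower semicontinuous. By monotonicity it can be computed from rational squares, so it depends measurably on $g$. If it is not a metric we replace it by the Euclidean metric; we will see that a.s.\ this does not happen for $h$ plus any continuous function. For $g=h$, the right side of \eqref{eq:tD} equals
\begin{equation}\label{eq:d}
d(x,y):=\sup_{A,A'}\inf_\fR\tau_h(A,A';\fR),
\end{equation}
where $A$ and $A'$ are rational squares containing $x$ and $y$ in their interiors. In this case the $\liminf$ in \eqref{eq:tD} may be replaced by a $\limsup$.

\emph{Step 1: pathwise convergence to $d$.} Given a bounded set $W$ and $\delta>0$, every path of diameter at least $\delta$ that meets $W$ crosses one of finitely many rational annuli. So there is a $\kappa>0$ such that, for large $n$,
\begin{equation}\label{eq:kappa}
\text{every lattice path of diameter at least $\delta$ that meets $W$ costs at least $\kappa$.}
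\end{equation}
In particular $d(x,y)>0$ for $x\ne y$.

We first prove (P3). By Lemma~\ref{lem:scales} and the lemmas of Fatou and Borel--Cantelli, a.s.\ for all large $m$ the event of that lemma holds for infinitely many $n$. Hence every point $x$ lies in arbitrarily small rational squares $\fB_{s/2}(z)$ with $\lim\beta^n_s(z)\le L\lim\alpha^n_s(z)$. If $y\ne x$ and $d(x,y)<\infty$, choose infinitely many of the corresponding annuli that are disjoint and separate $x$ from $y$. Their values $\lim\alpha^n_s(z)$ sum to at most $d(x,y)$, so they tend to zero. This gives (P3).

Two lattice paths that end close enough to such a point $x$ can be joined through a small cheap ring around $x$. This proves the triangle inequality for $d$.

For (P1), parametrize $\pi_n$ so that the time it spends at each vertex equals the weight of that vertex. Between times $t<t'$ the vertices visited, other than the first and last, cost at most $t'-t$ in total. By \eqref{eq:kappa} the paths are asymptotically equicontinuous. A subsequential limit $P$ satisfies $d(P(t),P(t'))\le t'-t$, and along that subsequence
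\[
\psi_n(\pi_n;f_n)\to\int e^{\xi f(P(t))}\,dt\ge\ell_f(P).
\]
Applying this to a subsequence that attains the $\liminf$ gives (P1).

For (P2), parametrize $P$ by $d$-length. Fix a small $\delta$, and take $\kappa$ from \eqref{eq:kappa} for a neighborhood of $P$. Choose a fine partition $(t_i)$ of mesh less than $\kappa/2$, and ignore steps with $P(t_i)=P(t_{i+1})$. By (P3), surround the points $P(t_i)$ by tiny rings of tiny total cost. By the definition of $d$, for large $n$ consecutive rings are joined by lattice paths whose costs exceed $t_{i+1}-t_i$ by as little as we like. These paths have diameter less than $\delta$ by \eqref{eq:kappa}, so $f_n$ is nearly constant on each of them. Concatenating them proves (P2).

\emph{Step 2: a.s., $\tD_{h+f}=e^{\xi f}\cdot d$ for all continuous $f$.} Put $\rho=e^{\xi f}\cdot d$. Applying (P1) and (P2) with $f_n=f*K_n$, we find that the right side of \eqref{eq:tD} for $g=h+f$ lies between
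\[
\ell:=\sup_\delta\rho(\fB_\delta(x),\fB_\delta(y))\qquad\text{and}\qquad\rho(x,y).
\]
So we must show that $\rho(x,y)\le\ell$ when $\ell<\infty$. Take paths $P_j$ with endpoints tending to $x$ and $y$ and with $\ell_f(P_j)\le\ell+o(1)$. Stop them on leaving a small fixed square around $x$. The stopped paths have bounded $d$-length, so a subsequence converges to a nonconstant path $P$ of finite $d$-length starting at $x$. By (P3) and (P1), $x$ is surrounded by arbitrarily small rings of arbitrarily small $d$-length. Such a ring joins a short initial piece of $P$ to $P_j$, for all large $j$. The same argument applies at $y$, and so $\rho(x,y)\le\ell$.

\emph{Step 3: the axioms.} By Fubini's theorem we can fix a realization of $\zeta$ for which all of the above holds for almost every $h$. With this realization, $g\mapsto\tD_g$ is a deterministic map. By \eqref{eq:d}, $\tD_h$ does not depend on the choice. We check that this map is a weak LQG metric. Axioms I and III follow from Step 2.

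For II, let $g=h+f$, and let $\fR\subset U$ be a rational square. Let $\rho_\fR(x,y)$ be given by \eqref{eq:tD} with this $\fR$ in place of the infimum. It is a function of $g|_U$. By (P1) and (P2), for distinct $x,y$ in the interior $\fR^\circ$,
\[
\tD_g(x,y;\fR)\le\rho_\fR(x,y)\le\tD_g(x,y;\fR^\circ).
\]
Hence $\tD_g(x,y;U)$ is the infimum of $\sum_i\rho_{\fR_i}(x_i,x_{i+1})$ over finite chains from $x$ to $y$ with $x_i,x_{i+1}\in\fR_i^\circ$ and $\fR_i\subset U$. This proves II.

For IV, let $h^z=h(\cdot+z)-h_1(z)$, and choose $z_n\in\frac1n\Z^2$ tending to $z$. The pair $(h^{z_n},\zeta(\cdot+nz_n))$ has the law of $(h,\zeta)$. So for each admissible triple,
\[
e^{-\xi h_1(z_n)}\Psi^n(A+z_n,A'+z_n;\fR+z_n)-\tau_{h^{z_n}}(A,A';\fR)\to0
\]
in probability. Moreover $\tau_{h^{z_n}}\to\tau_{h^z}$ in probability. Indeed, all of these fields have the same law, and $\tau_h$ can be approximated in probability by continuous functions of finitely many variables $(h,\phi)$. Sandwiching the translated sets between rational ones in \eqref{eq:d} gives $\tD_{h^z}=e^{-\xi h_1(z)}\tD_h(\cdot+z,\cdot+z)$ a.s. Together with Step 2, this is IV.

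For V, note that by (P1) the $d$-crossing distance of a rectangle is at most the $\liminf$ of its lattice crossing distances. By (P2) it is at least the $\limsup$ of those of a shorter and wider rectangle. So the tightness in Proposition~\ref{prop:cross} holds for $d$, uniformly over all $r>0$. The distances across and around an annulus are bounded above by finite sums, and below by finite minima, of such crossing distances. This proves V.

By (F1), we conclude that $d=cD_h$ a.s.\ for a deterministic $c\in(0,\infty)$.
\end{proof}

\subsection{The normalizing constant}

\begin{prop}\label{prop:const}
The constant $c$ in Proposition~\ref{prop:sub} does not depend on the subsequence.
\end{prop}

\begin{proof}
Suppose that two subsequences give constants $c$ and $c'$. By symmetry it suffices to show that $c'\le c+2\eps$ for every $\eps>0$. We will use one scale from the first subsequence to build cheap crossings at all larger scales.

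The \emph{filling} of a compact set is its union with the bounded components of its complement. Let $G^n$ be the following event. For every continuous path $P\subset\fB_3(0)$ of diameter at least $1$, there is a union $Z\subset\fB_6(0)$ of lattice paths in the $n$th model, of total cost at most $(c+\eps)\len(P)$, whose filling is connected and contains both endpoints of $P$.

We claim that a.s.\ $G^n$ holds for all large $n$ in the first subsequence. Otherwise take counterexamples $P_n$. The ring in $\fA_3(0)$ has bounded cost by (P2), and its filling contains $\fB_3(0)$. So $\len(P_n)$ must be bounded. Along a subsequence, $P_n$ converges to a path $P$ with $0<\len(P)\le\liminf\len(P_n)$. By (P3), surround the endpoints of $P$ by small rings, each of cost at most $\frac\eps4\len(P)$. For large $n$ their fillings contain the endpoints of $P_n$. By (P2), join these fillings by a lattice path of cost at most $(c+\frac\eps4)\len(P)$. This contradicts the choice of $P_n$, and proves the claim.

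Now return to the unit lattice. Fix a large $r$ in the first subsequence. For $z\in r\Z^2$, let $G_z$ be the event corresponding to $G^r$ after dilating by $r$ and translating by $z$. It has probability $\P[G^r]$ and is local in $B_{50r}(z)$.

Let $N\ge r$ be an integer, and let $\Gamma$ be an optimal continuum crossing of $\fB_N(0)$, of length $T$. Cut $\Gamma$ into consecutive pieces $P_i$ of diameter between $r$ and $2r$. Choose $z_i\in r\Z^2$ so that $P_i$ starts in $\fB_r(z_i)$; then $P_i\subset\fB_{3r}(z_i)$. If $G_{z_i}$ holds, let $Z_i$ be the set it provides for $P_i$. If not, let $Z_i$ be the lattice ring in $\fA_{3r}(z_i)$.

The fillings of consecutive sets $Z_i$ share a point of $\Gamma$, so their union is a continuum containing both ends of $\Gamma$. The outer boundary of a planar continuum is connected and contains its leftmost and rightmost points. Here it lies in $\bigcup_iZ_i$. Hence $\bigcup_iZ_i$ contains a lattice left--right crossing of $[-N,N]\times[-N-7r,N+7r]$, of cost at most
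\[
(c+\eps)T+\sum_{z\in r\Z^2:\ \Gamma\cap\fB_r(z)\ne\emptyset}w_r(z)F_z,
\qquad F_z=\frac{\beta^\eta_{3r}(z)}{w_r(z)}\one_{G_z^c}.
\]
By Proposition~\ref{prop:cross}, $\|F_z\|_{16}\le C(1-\P[G^r])^{1/32}$. By Remark~\ref{rem:scale}, we can therefore fix $r$ so that, for every $N\ge r$, the sum is at most $\eps T$ with probability at least $1/2$.

Rescale by $N$. With probability at least $1/2$, for infinitely many $N$ in the second subsequence, the $N$th model has a crossing of $[-1,1]\times[-1-7r/N,1+7r/N]$ of cost at most $(c+2\eps)\Psi^h_\LR(\fB_1(0))$. By (P1), the $\liminf$ of these costs is at least $c'\Psi^h_\LR(\fB_1(0))$. Thus $c'\le c+2\eps$.
\end{proof}

\section{The metric in a box}\label{s:box}

\subsection{Boundary conditions}

Put $n=S-1$. Let $\fh_n$ be discrete harmonic on $\frac1n([-S,2S)^2\cap\Z^2)$ and equal to $\eta_n$ elsewhere. Let $\fh$ be the harmonic part of $h$ on $\Omega$. By Lemma~\ref{lem:couple} and the Markov property, we may take
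\[
Y_S(nv)=\sqrt{2/\pi}\,(\eta_n-\fh_n)(v),\qquad\mathring h=h-\fh.
\]
This is the coupling in Theorem~\ref{thm:main}. Up to the factor $(n/S)^{\xi Q}\to1$, the metric $d_S$ is that of the $n$th model in $[0,1]^2$ with weights multiplied by $e^{-\xi\fh_n}$. Write $\langle f,\phi\rangle_n=n^{-2}\sum_vf(v)\phi(v)$.

\begin{lem}\label{lem:harm}
For $\phi\in C_c^\infty(\Omega)$ we have $\langle\eta_n-\fh_n,\phi\rangle_n\to(\mathring h,\phi)$ in $L^2$. Moreover, $\fh_n\to\fh$ in probability, uniformly on compact subsets of $\Omega$.
\end{lem}

\begin{proof}
Let $X_n=\langle\eta_n-\fh_n,\phi\rangle_n$ and $X=(\mathring h,\phi)$. By \eqref{eq:etan}, $\langle\eta_n,\phi'\rangle_n\to(h,\phi')$ in $L^2$ for every test function $\phi'$. The Markov property and the convergence of the discrete Green's function then give $\E X_n^2\to\E X^2$, and $\E[X_n(h,\phi')]\to\E[X(h,\phi')]$ whenever $\int\phi'=0$. These variables $(h,\phi')$ are dense in $\mathcal H$, so $\E X_nX\to\E X^2$. Hence $X_n\to X$ in $L^2$, and $\langle\fh_n,\phi\rangle_n\to(\fh,\phi)$.

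It remains to prove equicontinuity. Let $\mathsf a$ be the potential kernel of $\Z^2$, and let $\mathsf H$ be the exit distribution of $[-S,2S)^2$. The Green's function is $\sum_u\mathsf H(x,u)\mathsf a(u-y)-\mathsf a(x-y)$ \cite[Proposition 4.6.2]{LL}. It follows that
\[
\Var\big(\fh_n(\tfrac xn)-\fh_n(\tfrac yn)\big)=\frac\pi2\sum_u\big(\mathsf H(x,u)-\mathsf H(y,u)\big)\big(\mathsf a(u-y)-\mathsf a(u-x)\big).
\]
By the asymptotics of $\mathsf a$ \cite[Theorem 4.4.4]{LL}, this is at most $C|x-y|/n$ when $x/n$ and $y/n$ lie in a fixed compact subset of $\Omega$. Kolmogorov's criterion completes the proof.
\end{proof}

The next lemma says that paths gain nothing by touching the boundary of the square.

\begin{lem}\label{lem:bdy}
Almost surely, $D_{\mathring h}(\fB_\delta(x),\fB_\delta(y);(0,1)^2)\le D(x,y)$ for all $x,y\in[0,1]^2$ and $\delta>0$.
\end{lem}

\begin{proof}
For rational squares $A$ and $A'$, the function $t\mapsto D_h(A,A';\fB_t(0))$ is monotone. So outside a countable set of $t$, all of these functions are continuous. For such $t$ the analogue of the assertion holds for $h$ and $\fB_t(0)$. By Fubini's theorem it holds a.s.\ for some deterministic $t$. By scaling and translation it then holds a.s.\ for $h$ and $[0,1]^2$. Finally, on a neighborhood of $[0,1]^2$ and modulo constants, the law of $\mathring h$ is absolutely continuous with respect to that of $h$.
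\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, except for part 1]
The convergence of the fields is in Lemma~\ref{lem:harm}. By that lemma and Propositions~\ref{prop:sub} and~\ref{prop:const}, every sequence has a subsequence along which, a.s., $\fh_n\to\fh$ uniformly near $[0,1]^2$ and the models converge pathwise to $cD_h$. The constant $c$ is always the same. We use (P1) and (P2) with $f_n=-\fh_n$, cut off outside a neighborhood of the square.

Let $x\ne y$ and $(x_S,y_S)\to(x,y)$. The value $d_S(x_S,y_S)$ is an average of distances between nearby lattice points. Applying (P1) to a geodesic for the smallest of these gives $\liminf d_S(x_S,y_S)\ge cD(x,y)$. Conversely, Lemma~\ref{lem:bdy}, (P2) and a diagonal argument provide lattice points $(x_S,y_S)\to(x,y)$ with $\limsup d_S(x_S,y_S)\le cD(x,y)$. When $x=y$, take $x_S=y_S$ on the lattice. So $d_S\to cD$ a.s.\ along the subsequence, and hence in probability along the full sequence.

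If $\gamma>\gamma_{\rm c}$, then by (F3) we have $D(x,y)=\infty$ for some $x,y$ in the square. Part 2 follows.
\end{proof}

\subsection{Diameter upper bound and uniform convergence}

\begin{prop}\label{prop:equi}
Suppose that $Q\ge2$. For every $\eps>0$,
\[
\lim_{k_0\to\infty}\limsup_{S\to\infty}\P\Big[\max_{|x-y|\le2^{-k_0}}d_S(x,y)>\eps\Big]=0,
\]
where $x$ and $y$ range over $\frac1nV_S$. If $Q>2$ and $0<\chi<\xi(Q-2)$, then the variables $\max_{x\ne y}d_S(x,y)/|x-y|^\chi$ are tight.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:harm} we may drop the factor $e^{-\xi\fh_n}$ from the weights. Let $k_n$ be the largest $k$ with $2^{-k}\ge10/n$. A \emph{domino of level $k$} is a union of two adjacent dyadic squares of side $2^{-k}$ in $[0,1]^2$. Let $3\le k\le k_n$, $r=2^{-k}$ and $z\in r\Z^2\cap[0,1]^2$. If $k<k_n$, let $b_k(z)$ be the total cost of the optimal hard crossings of the level-$k$ dominoes contained in $\fB_{4r}(z)$. If $k=k_n$, let $b_k(z)$ be the total weight of the vertices in $\fB_{4r}(z)\cap[0,1]^2$. In each case the set being paid for is connected.

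Let $z_k(x)$ be a point of $2^{-k}\Z^2$ nearest to $x$. The sets attached to $z_k(x)$ and $z_{k+1}(x)$ intersect, because both contain horizontal and vertical crossings of a level-$k$ dyadic square containing $x$. For the same reason, the sets attached to $z_{k_0}(x)$ and $z_{k_0}(y)$ intersect if $|x-y|\le2^{-k_0}$. In that case
\begin{equation}\label{eq:chain}
d_S(x,y)\le\sum_{k=k_0}^{k_n}\big(b_k(z_k(x))+b_k(z_k(y))\big).
\end{equation}

We compare $b_k(z)$ with the continuum quantity $a_k(z)=\alpha^h_r(z)$. The ratios $b_k(z)/w_{8r}(z)$ and $b_k(z)/a_k(z)$ have bounded moments of all positive orders, by Proposition~\ref{prop:cross} and (F2). They are functions of $\zeta$ and of $(h-h_{8r}(z))|_{B_{8r}(z)}$. So they are independent of $h_{8r}(z)-h_1(z)$, which is a centered Gaussian of variance $\log\frac1{8r}$. There are at most $Cr^{-2}$ points $z$. Thus, for all $p\ge0$ and $\lambda>0$,
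\begin{equation}\label{eq:first}
\sum_z\E\Big[\big(e^{-\xi h_1(z)}b_k(z)\big)^{2/\xi}\,\one\{b_k(z)>\lambda a_k(z)\}\Big]\le C_p\,r^{2Q-4}\lambda^{-p}.
\end{equation}

Take $\lambda=k^{\vartheta/2}$, with $\vartheta$ as in (F4), and take $p$ large. Since $Q\ge2$, Markov's inequality shows that with probability at least $1-C/k_0$,
\begin{equation}\label{eq:ba}
b_k(z)\le k^{\vartheta/2}a_k(z)+k^{-2}e^{\xi h_1(z)}\qquad\text{for all $k_0\le k\le k_n$ and all $z$.}
\end{equation}
For $j\ge3$, every path from $x$ to $x+(3\cdot2^{-j},0)$ crosses all of the annuli $\fA_{2^{-k}}(z_k(x))$ with $k\ge j$. No point lies in more than three of these annuli. So by (F4) there is an a.s.\ finite $\Xi$, not depending on $n$, such that
\[
\sum_{k\ge j}a_k(z_k(x))\le\Xi j^{-\vartheta}\qquad\text{for all $x\in[0,1]^2$ and $j\ge3$.}
\]
Summing over dyadic ranges of $k$ gives $\sum_{k\ge k_0}k^{\vartheta/2}a_k(z_k(x))\le C\Xi k_0^{-\vartheta/2}$. Since $h_1$ is bounded on the square, \eqref{eq:chain} and \eqref{eq:ba} prove the first assertion.

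If $Q>2$, take $p=0$ and let $\lambda\to0$ in \eqref{eq:first}. For $t>0$ this gives
\[
\P\Big[\max_ze^{-\xi h_1(z)}b_k(z)>tr^\chi\Big]\le Ct^{-2/\xi}r^{2Q-4-2\chi/\xi}.
\]
The right side is summable over $k$, so the second assertion follows from \eqref{eq:chain} and the triangle inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, part 1]
By Proposition~\ref{prop:equi} and the triangle inequality, the functions $d_S$ are tight in $C([0,1]^4)$. A uniform limit is also a limit in the lower semicontinuous topology. So $D$ is continuous, and $d_S\to cD$ uniformly in probability. This implies Gromov--Hausdorff convergence. A continuous metric on a compact space induces the topology of that space. If $\gamma<\gamma_{\rm c}$, the two H\"older bounds follow from Proposition~\ref{prop:equi} and (F3).
\end{proof}

\end{document}
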